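\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{Ex}[thm]{Example}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\cd}{cd}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
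\newcommand{\ov}{\overline}

\begin{document}

\title{Genus 1 curves and zero-cycles on rationally connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that curves of genus $1$ account for every obstruction in the
Chow group of zero-cycles of a rationally connected variety. Let $k$ be a
field of characteristic $0$, and suppose that every genus $1$ curve of
cyclic type over a finite extension of $k$ has a rational point. We prove
that the degree map $\CH_0(X) \to \bZ$ is then an isomorphism for every
smooth projective rationally connected variety $X$ over $k$. As
consequences, period and index agree in the Brauer group of every function
field in one variable over $k$, and $k$ has the property $C_1^0$ of Kato
and Kuzumaki. Such a field need not be pseudo-algebraically closed. The
proof maps curves built from the Tate curve into symmetric powers of $X$.
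\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective rationally connected variety over a field
$k$ of characteristic $0$. This paper concerns the degree map
\[\deg : \CH_0(X) \to \bZ.\]
It is an isomorphism when $k$ is algebraically closed. Over other fields
its cokernel is cyclic of order the index of $X$, and its kernel $A_0(X)$
is a torsion group. Several basic problems of field arithmetic are
questions about this map. When $X$ is a Severi-Brauer variety one recovers
the index of a division algebra. When $X$ is a hypersurface of low degree
one meets Lang's property $C_1$. When $X$ is a moduli space of twisted
bundles one meets the period-index problem for Brauer classes on a curve
\cite{Lie08}.

One would like a condition on Galois cohomology which removes all these
obstructions at once. The natural guess is $\cd(k) \le 1$. Ax \cite{Ax}
showed that this does not imply $C_1$, but Kato and Kuzumaki \cite{KK}
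conjectured that it does imply the version of $C_1$ for zero-cycles, which
they called $C_1^0$. Colliot-Th\'el\`ene and Madore \cite{CTM} disproved
this with a cubic surface of index $3$ over a field of cohomological
dimension $1$. In the positive direction, it follows from the work of
Koll\'ar and Szab\'o \cite{KS} that $\CH_0(X) = \bZ$ if $k$ is
pseudo-algebraically closed (PAC). That hypothesis asks for rational
points on geometrically integral curves of every genus.

We show that genus $1$ is enough. In fact it suffices to consider the
curves of cyclic type introduced by Ciperiani and Krashen \cite{CK}, and
among these only the ones coming from a constant subgroup of prime order.
For a prime $p$, consider the following condition.
\begin{itemize}
\item[$(W_p)$] For every finite extension $k'/k$, every elliptic curve
$E/k'$ and every embedding $\bZ/p \to E$, the map
$H^1(k', \bZ/p) \to H^1(k', E)$ is zero.
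\end{itemize}

\begin{thm*}[\ref{main}]
Let $k$ be a field of characteristic $0$ satisfying $(W_p)$, and let $X$
be a smooth projective rationally connected variety over $k$. Then the
index of $X$ is prime to $p$, and $A_0(X)$ has no $p$-torsion. In
particular, if $(W_p)$ holds for all $p$, then $\deg : \CH_0(X) \to \bZ$
is an isomorphism.
\end{thm*}

The theorem also has a form with no hypothesis on $k$
(Corollary~\ref{towers}). The index of $X$, and any given element of
$A_0(X)$, can be killed by a finite tower of function fields of Weil
restrictions of genus $1$ curves. Ciperiani and Krashen studied the Brauer
classes split by one genus $1$ curve, and Clark and Saltman asked whether
every Brauer class is split by such a curve. This is true over number
fields \cite{AAS} and false in general \cite{RS}. Our result says that
once towers are allowed, genus $1$ curves remove the zero-cycle
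obstructions on all rationally connected varieties. By \cite{CTM}, towers
of Severi-Brauer varieties cannot do this.

The argument for the index extends a construction attributed to M.~Artin,
which smooths a polygon of lines in a cyclic Severi-Brauer variety (see
\cite{AAS}). In a general $X$ the polygon closes up only after $A_0$ is
known to vanish, and this vanishing is the main point of the paper. We
prove it using curves in the trace zero subvariety of a Weil restriction
of the Tate curve. We rely throughout on Koll\'ar's method of smoothing
curves over large fields \cite{Kol99, Kol04}. The comparison of rational
equivalence with $R$-equivalence on symmetric powers is in the spirit of
\cite{Kra}. The last step plays surjectivity of norms against
divisibility, as Kahn \cite{Kah} does over finite fields.

The paper is organized as follows. Section~\ref{trees section} places
certain rational curves in a single irreducible family.
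Section~\ref{tate section} contains the two constructions with the Tate
curve. In section~\ref{chow subsection} we prove the main theorem. We then
apply it to the period-index problem in section~\ref{perind subsection}
and to forms of low degree in section~\ref{forms subsection}. In
section~\ref{pac subsection} we construct fields which satisfy every
$(W_p)$ but are not PAC. The facts about symmetric powers are proved in
the appendix.

The conditions $(W_p)$ are sufficient but not necessary for our
conclusions on the index, and they fail for number fields. In particular
we do not settle the period-index problem for curves over number fields or
over arbitrary $C_1$ fields.

\subsection{Definitions and notation}

All fields have characteristic $0$, and $\ov k$ is an algebraic closure of
$k$. By a \emph{rationally connected variety} we mean one which is smooth,
projective, geometrically integral and geometrically rationally connected.
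A morphism $\gamma : \bP^1 \to Y$ is \emph{very free} if $\gamma^* T_Y$ is
ample. We write $R_{L/k}$ for Weil restriction and $N_{L/k}$ for norms and
pushforwards.

A field $k$ is \emph{large} if every smooth connected $k$-variety with a
rational point has a Zariski dense set of them. Finite extensions of large
fields are large. A large field is existentially closed in $k((t))$
\cite{Pop}, and we use this in the following form.
\begin{itemize}
\item[(S)] If $k$ is large and $R \subset k((t))$ is a finitely generated
$k$-algebra, then $\Spec R$ is geometrically integral and each of its
nonempty open subsets has a $k$-point.
\end{itemize}

A field is \emph{$p$-special} if all its finite extensions have degree a
power of $p$. Such a field contains $\mu_p$, its finite extensions are
towers of cyclic extensions of degree $p$, and it is large \cite{CT00}. A
\emph{$p$-special closure} of $k$ is the fixed field of a Sylow
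$p$-subgroup of $\Gal(\ov k/k)$.

We will use four known results on a rationally connected variety $Y$ over
$k$.
\begin{itemize}
\item[(F1)] \cite[Theorem~23]{Kol04} If $k$ is large and $x, y \in Y(k)$
are $R$-equivalent, there is a very free $\gamma : \bP^1_k \to Y$ with
$\gamma(0) = x$ and $\gamma(\infty) = y$. By deforming $\gamma$, one sees
that each $R$-equivalence class is Zariski dense.
\item[(F2)] \cite[Theorem~2]{Kol04} The specialization map
$\CH_0(Y_{k((t))}) \to \CH_0(Y)$ is an isomorphism.
\item[(F3)] \cite[Theorem~16]{KS} For any $x, y \in Y(k)$ there is a
family of very free curves sending $0$ to $x$ and $\infty$ to $y$,
parametrized by a geometrically irreducible $k$-variety.
\item[(F4)] \cite[Proposition~11]{CT05} There is an integer $N > 0$ which
annihilates $A_0(Y_F)$ for every field extension $F/k$.
\end{itemize}

\section{Families of rational curves} \label{trees section}

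Fix a rationally connected variety $Y$ over $k$. A \emph{tree} is a
morphism $f : R \to Y$ from a connected nodal curve of arithmetic genus
$0$ such that $f^* T_Y$ is globally generated. Let $\fM_n$ be the stack of
trees with $n$ distinct smooth marked points. We impose no stability
condition.

Since $H^1(R, f^*T_Y(-x)) = 0$ for every smooth point $x$, the stack
$\fM_n$ is smooth and each evaluation map $\fM_n \to Y$ is smooth. Trees
with $R$ irreducible are dense in $\fM_n$. Forgetting the marked points
therefore gives a bijection on geometric irreducible components.

\begin{defn}
A \emph{family} is an irreducible component $H$ of $(\fM_0)_{\ov k}$. We
write $H_n$ for the corresponding component of $(\fM_n)_{\ov k}$. The
family $H$ is \emph{good} if the generic fiber of the evaluation map
$H_2 \to (Y \times Y)_{\ov k}$ is nonempty and geometrically irreducible.
\end{defn}

If $H$ is good, then the evaluation maps $H_2 \to Y_{\ov k}$ and
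$H_1 \to Y_{\ov k}$ also have geometrically irreducible generic fibers.
Galois conjugates of good families are good.

\begin{Prop} \label{three curves}
Let $k$ be large and let $L/k$ be a nontrivial finite Galois extension.
Suppose $a, b \in Y(k)$ become $R$-equivalent over $L$. After replacing
$a$ by an $R$-equivalent $k$-point, there are very free curves
$\psi_a, \psi_b$ defined over $k$ and $\gamma$ defined over $L$, all in
one good family, such that
\[\psi_a(0) = \gamma(0) = a, \qquad \psi_b(\infty) = \gamma(\infty) = b.\]
\end{Prop}

Before the proof we record a lemma. A \emph{leaf} of a tree is a component
which meets the rest of the tree in a single point.

\begin{Lem} \label{tree lemma}
\begin{enumerate}
\item There is a good family containing a very free curve.
\item If a tree over $\ov k$ has two disjoint leaves which belong to good
families, then the tree itself belongs to a good family.
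\item Let $k$ be large and let $f : R \to Y$ be a tree over $k$ with a very
free geometric component. Let $x_1, \dots, x_n$ be marked $k$-points, with
$n = 1$ or $2$, such that $H^1(R, f^*T_Y(-\sum x_i)) = 0$. Then the family
of $f$ contains a very free curve $\bP^1_k \to Y$ which takes the values
$f(x_i)$ at $n$ distinct rational points.
\end{enumerate}
\end{Lem}

\begin{proof}
For (1) and (2) we work over $\ov k$. The generic fiber of
$H_2 \to Y \times Y$, if nonempty, is smooth and connected. Hence $H$ is
good as soon as this fiber receives a morphism from a geometrically
irreducible scheme or stack. So (1) follows from (F3), applied to the two
tautological points of $Y$ over $\ov k(Y \times Y)$.

For (2), let $H', H''$ be the families of the two leaves, and let $J$ be
the family of the tree which remains when they are removed. Gluing gives a
morphism
\[W = H'_2 \times_Y J_2 \times_Y H''_2 \longrightarrow \fM_2,\]
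whose image contains our tree with a marked point on each of the two
leaves. The stack $W$ is smooth over $J_2$ with geometrically irreducible
generic fiber, so it is irreducible. Both evaluation maps of $J_2$ are
dominant and $H', H''$ are good. Therefore $W \to Y \times J_2 \times Y$
has geometrically irreducible generic fiber, and so does
$W \to Y \times Y$. The criterion above now applies.

For (3), smooth the pointed curve $R$ over $k[[t]]$. By the vanishing of
$H^1$, the morphism $f$ extends to the smoothing with constant values along
the marked sections. The general member is very free, by semicontinuity
applied to $H^1(R_{\ov k}, f^*T_Y(-y - y')) = 0$, where $y, y'$ lie on the
very free component. Now spread out and apply (S).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{three curves}]
The very free curves of the family in Lemma~\ref{tree lemma}(1) cover a
dense open subset of $Y_{\ov k}$. By (F1) we may move $a$ into this subset.
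Let $\eta$ be such a curve through $a$, defined over a finite extension
$M \neq k$. By (F1) there is also a very free curve $\gamma_0$ over $L$
from $a$ to $b$.

Take a copy of $\bP^1_k$ contracted to $a$, and attach $\eta$ at a closed
point with residue field $M$. Extend scalars to $L$ and attach $\gamma_0$
by its point $0$ at a rational point. Mark a rational point $x_1$ of the
contracted component and the point $x_2 = \infty$ of $\gamma_0$. Then
$H^1(f^*T_Y(-x_1-x_2)) = 0$. Indeed, this bundle is a sum of copies of
$\mc O(-1)$ on the contracted component, and it is globally generated on
every leaf. The conjugates of $\eta$ supply at least two good leaves. By
Lemma~\ref{tree lemma}(2) and (3), there is a very free curve $\gamma_1$
over $L$ from $a$ to $b$ which lies in a good family $J$.

Next, regard the source $\bP^1_L$ of $\gamma_1$ as a curve over $k$, and
attach it to a contracted $\bP^1_k$ at a closed point with residue field
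$L$. Attaching by $0$ gives a tree $R_a$ over $k$, and attaching by
$\infty$ gives a tree $R_b$. Over $\ov k$, both arise from points of the
fiber product over $Y$ of the stacks $(\sigma J)_1$, for
$\sigma \in \Gal(L/k)$. Each factor is smooth over $Y$ with geometrically
irreducible generic fiber, so this fiber product is irreducible. Thus
$R_a$ and $R_b$ lie in the same family, which is good by
Lemma~\ref{tree lemma}(2).

Finally we apply Lemma~\ref{tree lemma}(3) three times. Marking a rational
point on the contracted component of $R_a$ or of $R_b$ gives $\psi_a$ or
$\psi_b$. Marking on $(R_a)_L$ such a point together with the point
$\infty$ of the leaf $\gamma_1$ gives $\gamma$.
\end{proof}

\section{Constructions with the Tate curve} \label{tate section}

Throughout this section $k$ is large, $Y$ is a rationally connected variety
over $k$, and $L/k$ is cyclic of prime degree $p$. We fix a generator
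$\sigma$ of $\Gal(L/k)$ and let $\chi \in H^1(k, \bZ/p)$ be the
corresponding character. Both constructions use the following standard
lemma.

\begin{Lem} \label{lifting}
Let $\mc C$ be a flat projective curve over $k[[s]]$ with nodal special
fiber $C_0$. Let $\nu : \widetilde C_0 \to C_0$ be the normalization and
let $Z$ be the preimage of the nodes. Suppose $f_0 : C_0 \to Y$ satisfies
$H^1(\widetilde C_0, \nu^* f_0^*T_Y(-Z)) = 0$. Then the scheme
$\Hom(\mc C, Y)$ is smooth over $k[[s]]$ at $f_0$. In particular $f_0$
extends to $\mc C$.
\end{Lem}

\begin{proof}
The subsheaf $\nu_*(\nu^*f_0^*T_Y(-Z))$ of $f_0^*T_Y$ has finite colength,
so $H^1(C_0, f_0^*T_Y) = 0$. This group contains the obstructions to
deforming $f_0$. The last assertion is Hensel's lemma.
\end{proof}

\subsection{Polygons and curves of cyclic type}

\begin{Prop} \label{polygon}
Suppose $y \in Y(L)$ is $R$-equivalent to $\sigma y$ over $L$. Then there
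are an elliptic curve $E/k$, an embedding $\bZ/p \to E$ and a $k$-morphism
$D \to Y$, where $D$ is the homogeneous space given by the image of $\chi$
in $H^1(k, E)$.
\end{Prop}

\begin{proof}
Let $E$ be the Tate curve over $k((t))$ with parameter $t^p$, and let $T$
be the point of order $p$ represented by $t$. The special fiber of the
minimal regular model of $E$ is a polygon with $p$ sides, which
translation by $T$ rotates by one step. Twist this model by $\chi$, acting
through translation by $T$. We obtain a flat projective model over
$k[[t]]$ of the homogeneous space attached to $\chi$ and $T$.

The special fiber $\Pi$ of the twist has normalization $\bP^1_L$. It has a
single node, with residue field $L$, at which $0$ and $\infty$ are
identified by means of $\sigma^{\pm 1}$. After interchanging $0$ and
$\infty$ if necessary, a $k$-morphism $\Pi \to Y$ is the same as an
$L$-morphism $\gamma : \bP^1_L \to Y_L$ with
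$\gamma(\infty) = \sigma(\gamma(0))$. By (F1) there is a very free such
$\gamma$. Lemma~\ref{lifting} gives the required data over $k((t))$, and
(S) gives them over $k$.
\end{proof}

\subsection{Curves in the trace zero variety}

For an elliptic curve $E$, let $V$ be the kernel of the sum map
$E^p \to E$, and let $\tau$ be the cyclic shift of the coordinates. If
$W \subset V$ is stable under $\tau$, we write $W^\chi$ for its twist, so
that
\[W^\chi(F) = \{x \in W(F \otimes_k L) \mid \sigma x = \tau x\}.\]
Thus $V^\chi$ is the kernel of the trace $R_{L/k} E_L \to E$.

\begin{thm} \label{trace zero}
Assume $\mu_p \subset k$, and let $a, b \in Y(k)$ be $R$-equivalent over
$L$. Then there are an elliptic curve $E/k$, a line bundle
$u \in \Pic^0(V^\chi)$, a smooth geometrically connected projective curve
$C^\chi \subset V^\chi$ and a morphism $f : C^\chi \to Y$ such that
\begin{enumerate}
\item $f_*(u|_{C^\chi}) = [b] - [a]$ in $\CH_0(Y)$, and
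\item $f_* : A_0(C^\chi_M) \to A_0(Y_M)$ is zero for some finite extension
$M/L$.
\end{enumerate}
\end{thm}

We first construct the curve and a model of it, and then prove the theorem.
Until the final step we work over $K = k((t))$, with $v(t) = 1$, and $E$ is
the Tate curve with parameter $t^p$. Fix a primitive $p$th root of unity
$\zeta$. Then $E[p]$ is generated by the $K$-points $\zeta$ and $t$. We
identify $E[p]$ with the fixed locus of $\tau$ on $V$ by the diagonal
embedding, and we put
\[x_j = \zeta^{-1} t^j \in E[p], \qquad 0 \le j < p.\]
By an \emph{orbit sum} we mean a cycle $\sum_{i=0}^{p-1} \tau^i y$, where
$y$ is a geometric point.

\begin{Lem} \label{curve}
There are a $\tau$-linearized line bundle $u \in \Pic^0(V)$ and a
$\tau$-stable smooth geometrically connected projective curve
$C \subset V$ containing the $x_j$, both defined over $K$, such that
$u|_C$ is the class of a $K$-rational divisor
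\[\fd = x_0 + \dots + x_{p-1} + \fe,\]
where $\fe$ is an integer combination of orbit sums.
\end{Lem}

\begin{proof}
We say that an eigenvector for the action of $\tau$ on functions or on
sections has \emph{weight} $i \in \bZ/p$ if its eigenvalue is $\zeta^i$.
Let $w : E[p] \to \bZ/p$ be the homomorphism with $w(\zeta) = 1$ and
$w(t) = 0$. The $x_j$ are exactly the points where $w = -1$.

The isogeny $\lambda = 1 - \tau : V \to V$ has kernel $E[p]$. The
automorphism $\tau$ commutes with $\lambda$ and with translation by $E[p]$.
Hence $\lambda_* \mc O_V$ is a sum of $\tau$-linearized line bundles in
$\Pic^0(V)$, indexed by the characters of $E[p]$. If $x \in E[p]$ and
$\lambda y = x$, then $\tau y = y - x$. So $\tau$ acts on
$\lambda^{-1}(x)$ as translation by $-x$. Consequently one of the summands,
which we call $u$, has weight $w(x)$ at every fixed point $x$.

Let $\mc H$ be an ample linearized line bundle and put
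$\mc L = u \otimes \mc H^{\otimes pm}$. This also has weight $w(x)$ at $x$.
For $m$ large, $H^0(V, \mc L)$ surjects onto the sections over each
geometric subscheme of length $p$. This applies to the free orbits of
$\tau$ and to the first order neighborhoods of the fixed points. For
$1 \le i \le p-2$ choose a general section $s_i$ of weight $i$, and let $C$
be the common zero scheme of these sections. For $p = 2$ this means
$C = V$.

The sections of a given weight have no base point outside $E[p]$. By
Bertini's theorem, $C$ is a smooth curve away from $E[p]$. Now let
$x \in E[p]$. If $w(x) = i$ with $1 \le i \le p-2$, then $s_i(x) \neq 0$,
so $x \notin C$.

Suppose instead that $w(x) \in \{0, -1\}$. Then all the $s_i$ vanish at
$x$. In $T_x^*V$ each nonzero weight occurs once, so in
$T_x^*V \otimes \mc L_x$ each weight other than $w(x)$ occurs once. The
differentials of the $s_i$ span the lines of weights $1, \dots, p-2$.
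Therefore $C$ is a smooth curve at $x$, and $T_x^*C \otimes \mc L_x$ has
the remaining weight $-1 - w(x)$. It follows that the weight $\kappa(x)$ of
$T_x^*C$ is $-1$ when $w(x) = 0$, and is $1$ when $w(x) = -1$. As a
complete intersection of ample divisors, $C$ is geometrically connected.

By Hilbert's Theorem~90, $u|_C$ has a nonzero invariant rational section.
Let $\fd$ be its divisor, which is $\tau$-invariant. Its multiplicity $n$
at a fixed point $x$ satisfies $n \kappa(x) + w(x) = 0$ in $\bZ/p$. Thus
$n \equiv 0$ if $w(x) = 0$, and $n \equiv 1$ if $w(x) = -1$. So $\fd$ has
the stated form.
\end{proof}

The line bundle $u$ descends to $V^\chi$, and $\fd$ descends to a divisor
of degree $0$ on $C^\chi$ in the class $u|_{C^\chi}$. We keep the same
names for them. The $x_j$ are $K$-points of $C^\chi$, and $\tau$ still acts
on $C^\chi$.

\begin{Lem} \label{model}
After replacing $K$ by $k((s))$, where $s$ is a suitable root of $t$, the
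curve $C^\chi$ has a regular projective model $\mc C$ with an action of
$\tau$. Its special fiber is nodal and can be written as a union of
subcurves without common components,
\[C_0 = B_a \cup \Lambda \cup B_b,\]
with the following properties.
\begin{enumerate}
\item $B_a$ and $B_b$ are disjoint and $\tau$-stable, and their components
are smooth.
\item $\Lambda$ is a disjoint union of projective lines over fields which
contain $L$. Each line meets $B_a$ only at $0$ and $B_b$ only at $\infty$.
\item The point $x_0$ specializes to a smooth point of $C_0$ on $B_b$. The
points $x_1, \dots, x_{p-1}$ specialize to smooth points of $C_0$ on $B_a$.
\end{enumerate}
\end{Lem}

\begin{proof}
We use the Berkovich space of $C^\chi$ \cite{Ber}. Tate's uniformization
gives a continuous map $v : E^{\mathrm{an}} \to \bR/p\bZ$. For a point
$y = (y_0, \dots, y_{p-1})$ of $(C_{KL})^{\mathrm{an}}$, let $\delta(y)$ be
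the largest of the distances from $v(y_i)$ to $0$. This function is
invariant under both $\sigma$ and $\tau$. It therefore descends to a
continuous $\tau$-invariant function on $(C^\chi)^{\mathrm{an}}$. We have
$\delta(x_j) = \min(j, p-j)$.

The key observation is this:
\begin{equation} \label{key}
\text{if $\delta(y) \notin \bZ$, then $L$ embeds in the residue field of
the valued field $\mc H(y)$.}
\end{equation}
Here $\mc H(y)$ is the completed residue field of $y$. If $L$ does not
embed, then $\mc H(y) \otimes_k L$ is a field with a unique extension of
the valuation. The coordinates $y_i$ are conjugate under $\sigma$, so all
the $v(y_i)$ are equal. Their sum is $0$ in $\bR/p\bZ$, so their common
value is an integer. This proves \eqref{key}.

The curve $C^\chi$ has positive genus and a rational point, and the residue
characteristic is $0$. So after adjoining a root of $t$, its minimal
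regular model has reduced nodal special fiber. The automorphism $\tau$ acts
on this model. To \emph{subdivide} such a model, adjoin a square root of
the uniformizer and blow up the nodes. The result is again a regular
equivariant model, in which each node $c$ has been replaced by a smooth
conic over $k(c)$.

Subdivide once. Then all components are smooth, and every node lies on two
different components. Each component $\Gamma$ defines a divisorial
valuation, and hence has a value $\delta(\Gamma)$. Choose
$\epsilon \in (0,1)$ different from all these values. Say that $\Gamma$ has
\emph{type $b$} if $\delta(\Gamma) < \epsilon$, and \emph{type $a$}
otherwise.

Let $c$ be a node joining components of different types. The monomial
valuations at $c$ form a path between the two divisorial valuations, and
some interior point of this path has $\delta = \epsilon$. The residue field
of that valuation is $k(c)$ or a rational function field over $k(c)$. By
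\eqref{key}, $L$ embeds in $k(c)$.

Similarly, $x_j$ specializes to a smooth $k$-point of some component
$\Gamma$. It is joined to the valuation of $\Gamma$ by a path of monomial
valuations whose residue fields are $k$ or rational over $k$. By
\eqref{key}, $\delta$ does not take the value $\epsilon$ on this path. So
$\Gamma$ has type $b$ if $j = 0$, and type $a$ otherwise.

Now subdivide a second time. Each node $c$ is replaced by $\bP^1_{k(c)}$.
A line joining two components of the same type is given that type. The
remaining lines form $\Lambda$, and $B_a, B_b$ are the unions of the
components of types $a, b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{trace zero}]
Choose $\psi_a, \psi_b, \gamma$ in a good family $H$ as in
Proposition~\ref{three curves}. Moving $a$ does not change its class in
$\CH_0(Y)$. Let $\mc C$ be the model of Lemma~\ref{model}, and write
$K = k((s))$. Let $\fd_0$ be the zero-cycle on $C_0$ to which $\fd$
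specializes. Let $\Sigma$ be the union of its support and the nodes of
$C_0$.

\emph{The morphism $f$.} On each component of $B_a$ choose a rational
function of large degree with a zero at every point of $\Sigma$ on that
component. On each component of $B_b$ choose one of large degree with a
pole at every such point. On each line of $\Lambda$ take the standard
coordinate. These functions glue to a morphism $h_0 : C_0 \to \bP^1_k$.
Define $f_0 : C_0 \to Y$ by
\[f_0 = \psi_a \circ h_0 \text{ on } B_a, \qquad
f_0 = \psi_b \circ h_0 \text{ on } B_b, \qquad
f_0 = \gamma \circ h_0 \text{ on } \Lambda.\]
The last formula uses a chosen embedding of $L$ in the field of each line.
The three pieces agree at the nodes, because $a$ and $b$ are $k$-points.

The three rational curves are very free, and $h_0$ has large degree on the
components of $B_a$ and $B_b$. So Lemma~\ref{lifting} applies to $f_0$. It
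also applies to $h_0$, with $\bP^1$ as target. Choose extensions of $f_0$
and $h_0$ to $\mc C$, and let $f$ and $h$ be their generic fibers.

\emph{The class $f_* \fd$.} For a closed point $c$ in the support of
$\fd_0$ we have, in $\CH_0(Y)$,
\[f_{0*}[c] = \begin{cases} \deg(c)\,[b] & \text{if } c \in B_b, \\
\deg(c)\,[a] & \text{otherwise.} \end{cases}\]
For $c \in \Lambda$ this holds because $\gamma$ joins $f_0(c)$ to $a$ over
$k(c)$. Since $\fd$ has degree $0$, we get
$f_{0*}\fd_0 = m([b] - [a])$, where $m$ is the degree of the part of $\fd$
which specializes into $B_b$.

As $B_b$ is $\tau$-stable, every orbit sum contributes $0$ or $p$ to $m$.
By Lemmas~\ref{curve} and \ref{model}(3), $m \equiv 1 \pmod p$. Moreover
$[b] - [a]$ vanishes over $L$, so it is killed by $p$. Thus $f_*\fd$
specializes to $[b] - [a]$, and (F2) gives
\begin{equation} \label{class}
f_*(u|_{C^\chi}) = [b] - [a] \quad \text{in } \CH_0(Y_K).
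\end{equation}

\emph{A geometric deformation of $f$.} Put $g = \psi_a \circ h$. We claim
that $f$ and $g$ lie in the same geometric connected component of the
smooth locus of $\Hom(C^\chi, Y)$.

Let $U$ be the $\ov k$-variety of very free morphisms $\bP^1 \to Y$ in the
family $H$. It is irreducible, and evaluation at $0, \infty$ is a smooth
morphism $U \to Y \times Y$. Its generic fiber is geometrically irreducible
because $H$ is good. Let $e$ run over the geometric components of
$\Lambda$, and let $P$ be the variety of tuples
$(\psi, \psi', (\gamma_e))$ of elements of $U$ such that
\[\gamma_e(0) = \psi(0), \qquad \gamma_e(\infty) = \psi'(\infty)
\qquad \text{for all } e.\]
The projection $P \to U \times U$ is smooth with geometrically irreducible
generic fiber. Hence $P$ is irreducible.

Composing with $h_0$ as above, each point of $P$ defines a morphism
$(C_0)_{\ov k} \to Y$ to which Lemma~\ref{lifting} applies. The family $H$
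contains $\psi_a$, so it is Galois stable and contains every conjugate of
$\gamma$. Therefore $f_0$ comes from a point of $P$. So does
$\psi_a \circ h_0$, by taking every entry of the tuple to be $\psi_a$.

It follows that $f$ and $g$ extend to sections of one connected component
of the smooth locus of $\Hom(\mc C, Y)$ over $\ov k[[s]]$. This component
is regular, hence irreducible. Its generic fiber is thus connected and has
a rational point, so it is geometrically connected. This proves the claim.

\emph{Specialization to $k$.} By the claim, $f$ and $g$ are $K$-points of a
smooth geometrically connected quasi-projective variety $W$ parametrizing
morphisms $C^\chi \to Y$. The objects $E, u, C^\chi, f, h, W$ and the
rational equivalence \eqref{class} spread out over a smooth finitely
generated $k$-subalgebra of $K$. We may assume that the properties just
established hold in every fiber. By (S) we obtain such data over $k$, for
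which we keep the same notation. This proves (1).

For (2), let $N$ be as in (F4). Over $\ov k$, join $f$ and $g$ by a smooth
connected curve mapping to $W$. On its smooth compactification, the
difference of the two points is divisible by $N$ in the Picard group. Hence
over some finite extension $M/L$, the graphs of $f$ and $g$ differ by
$N\Theta$ for some $\Theta \in \CH_1((C^\chi \times Y)_M)$. Let
$z \in A_0(C^\chi_M)$. Then $g_* z = 0$, since $g$ factors through $\bP^1$.
So $f_* z = N \Theta_* z$, which vanishes by (F4).
\end{proof}

\section{Applications} \label{applications section}

\subsection{The Chow group of zero-cycles} \label{chow subsection}

\begin{thm} \label{main}
Suppose $k$ satisfies $(W_p)$, and let $X$ be a rationally connected
variety over $k$. Then $\deg : \CH_0(X) \otimes \bZ_{(p)} \to \bZ_{(p)}$ is
an isomorphism. If $k$ is moreover $p$-special, then $A_0(X) = 0$ and
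$X(k)$ is Zariski dense in $X$.
\end{thm}

We begin with the consequences of $(W_p)$ for Galois cohomology. Note that
$(W_p)$ passes to all algebraic extensions of $k$, by a limit argument.

\begin{Lem} \label{cohomology}
Suppose $k$ is $p$-special and satisfies $(W_p)$. Let $E$ be an elliptic
curve over a finite extension $k'$ of $k$. Then:
\begin{enumerate}
\item $H^1(k', E) = 0$;
\item $\cd(k) \le 1$;
\item $E(k') = N_{M/k'} E(M) + n E(k')$ for every finite extension $M/k'$
and every $n > 0$.
\end{enumerate}
\end{Lem}

\begin{proof}
The Galois group acts on $E[p]$ through a $p$-group. So multiplication by
$p$ is a composite of two isogenies whose kernels are isomorphic to
$\bZ/p$. By $(W_p)$ each of them is injective on $H^1$. As $H^1(k', E)$ is
a $p$-primary torsion group, (1) follows.

Let $L/k'$ be cyclic of degree $p$, and let $Y$ be a Severi-Brauer variety
over $k'$ split by $L$. Any two points of $Y(L)$ are $R$-equivalent. By
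Proposition~\ref{polygon} and (1), $Y$ has a $k'$-point. Thus
$\Br(L/k') = 0$. Every finite extension is a tower of such extensions, so
$\Br(k') = 0$ for all $k'$. This gives (2) by \cite[II.3.1]{Ser}.

By (1), the Kummer sequence identifies $E(k')/n$ with $H^1(k', E[n])$, and
likewise over $M$. By (2), corestriction is surjective on $H^1$ of a finite
module \cite[I.3.3]{Ser}. This gives (3).
\end{proof}

Restriction to a $p$-special closure is injective on $p$-torsion. So part
(1) shows that, for any $k$, condition $(W_p)$ is equivalent to the
vanishing of $H^1(k', E)[p]$ for all finite $k'/k$ and all elliptic curves
$E/k'$.

\begin{proof}[Proof of Theorem~\ref{main}]
By restriction and corestriction we may assume that $k$ is $p$-special. We
may also assume $\dim X > 0$. We use the rationally connected models $Y_n$
of $\Sym^n X$ and the homomorphisms $c : \CH_0(Y_n) \to \CH_0(X)$ described
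in the appendix.

\emph{The group $A_0(X)$ is zero.} Every element of $A_0(X)$ dies over
$\ov k$, hence over a finite tower of cyclic extensions of degree $p$. Our
hypotheses hold for each field of the tower. So it suffices to show that
$z \in A_0(X)$ is zero if $z_L = 0$, where $L/k$ is cyclic of degree $p$.

By Lemma~\ref{symmetric}(1) we have $z = c([b] - [a])$, where
$a, b \in Y(k)$ are $R$-equivalent over $L$ and $Y = Y_n$ for some $n$.
Take $E, u, C^\chi, f, M$ as in Theorem~\ref{trace zero}. The dual of
$V^\chi$ is the abelian variety $(R_{L/k}E_L)/E$. We therefore have an
exact sequence
\[E(L) \longrightarrow \Pic^0(V^\chi) \longrightarrow H^1(k, E).\]
The first map sends $y$ to $N_{L/k}\, \pi^*([y] - [0])$, where
$\pi : V^\chi_L = V_L \to E_L$ is the first projection. By
Lemma~\ref{cohomology}(1), $u$ is the image of some $y \in E(L)$.

For each finite extension $F/L$ consider the homomorphism
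\[\phi_F : E(F) \to A_0(Y_F), \qquad
\phi_F(x) = f_*\big(\pi^*([x] - [0])|_{C^\chi_F}\big).\]
These homomorphisms commute with norms. By Theorem~\ref{trace zero} we have
$[b] - [a] = N_{L/k}\, \phi_L(y)$ and $\phi_M = 0$. Let $N$ be as in (F4).
By Lemma~\ref{cohomology}(3) we can write $y = N_{M/L}(y') + N y''$, with
$y' \in E(M)$ and $y'' \in E(L)$. Then
\[\phi_L(y) = N_{M/L}\, \phi_M(y') + N \phi_L(y'') = 0.\]
Hence $[b] = [a]$ and $z = 0$.

\emph{The set $X(k)$ is not empty.} The variety $X$ has a point over some
finite extension. Descending through a tower again, we may assume that
there is a point $x \in X(L)$, where $L/k$ is cyclic of degree $p$ with
generator $\sigma$. By the first part, applied over $L$, we have
$[x] = [\sigma x]$ in $\CH_0(X_L)$.

By Lemma~\ref{symmetric}(2) there are $n \equiv 1 \pmod p$ and a point
$y \in Y_n(L)$ which is $R$-equivalent to $\sigma y$.
Proposition~\ref{polygon} gives a morphism $D \to Y_n$, and $(W_p)$ gives a
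$k$-point of $D$. So $X$ has a zero-cycle of degree $n$, and hence a closed
point of degree prime to $p$. This point is rational because $k$ is
$p$-special. Finally $X(k)$ is dense because $k$ is large.
\end{proof}

\subsection{Period and index} \label{perind subsection}

We now use Lieblich's method \cite{Lie08, Lie11} of bounding the index of a
Brauer class by finding points on spaces of twisted bundles.

\begin{thm} \label{perind}
Suppose $k$ satisfies $(W_p)$, and let $F$ be a function field in one
variable over $k$. Then $\ind(\alpha) = \per(\alpha)$ for every
$\alpha \in \Br(F)$ of $p$-power order.
\end{thm}

\begin{proof}
The hypotheses are inherited by finite extensions of $F$. So the usual
induction reduces us to the case $\per(\alpha) = p$. We may replace $k$ by
a $p$-special closure of its algebraic closure in $F$, since this does not
change the index. Then $F = k(C)$ for a smooth geometrically connected
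projective curve $C$.

Let $\mc C \to C$ be the stack obtained by taking $p$th roots of the points
at which $\alpha$ ramifies. Then $\alpha$ extends to $\mc C$, where it is
represented by a $\mu_p$-gerbe \cite{Lie11}. It suffices to find a twisted
vector bundle of rank $p$ on this gerbe.

At a geometric stacky point, the inertia group of the gerbe is abelian of
order $p^2$. Exactly $p$ of its characters extend the standard character of
$\mu_p$. Call a twisted bundle of rank $p$ \emph{regular} if at each such
point it contains each of these characters once. The determinant of a
regular bundle is a line bundle on $\mc C$. Its local characters do not
depend on the bundle, and they are Galois invariant. Choose a line bundle
$\mc N$ on $\mc C$, defined over $k$, with these local characters.

Over $\ov k$ there is a twisted line bundle, by Tsen's theorem. Tensoring
with its inverse identifies the regular bundles of determinant $\mc N$ with
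the following objects: rank $p$ bundles on $C_{\ov k}$ with a fixed
determinant and a full flag at each branch point. In any bounded family,
and for $m$ large, every underlying bundle is an extension of one fixed
line bundle by $\mc O(-m)^{\oplus (p-1)}$. Hence all members of a bounded
family occur in a family whose base $S$ is the product of an affine space
and flag varieties.

Let $\mc V$ be a nonzero twisted bundle defined over $k$, and put
$\mc W = \mc V(-n)^{\oplus r}$. Inside the Quot space of $\mc W$ \cite{OS},
let $Q$ be the reduced locus of regular quotients $\mc E$ with determinant
$\mc N$ and $\mathrm{Ext}^1(\mc W, \mc E) = 0$. It is of finite type over
$k$, and it is nonempty for $n$ and $r$ large. The groups
$\Hom(\mc W, \mc E)$ form a vector bundle over the open subset of $S$ where
$\mathrm{Ext}^1$ vanishes. The surjections form an open subset of this
vector bundle, which maps onto $Q_{\ov k}$. Thus $Q$ is geometrically
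integral and geometrically unirational.

By Theorem~\ref{main}, a smooth projective model of $Q$ has a dense set of
$k$-points. So $Q(k) \neq \emptyset$, and we obtain the required bundle.
\end{proof}

\subsection{Forms of low degree} \label{forms subsection}

Recall from \cite{KK} that $k$ is $C_1^0$ if, over every finite extension
of $k$, every hypersurface of degree $d \le n$ in $\bP^n$ has a zero-cycle
of degree $1$. The hypersurface may be singular.

\begin{cor} \label{forms}
If $k$ satisfies $(W_p)$, then its $p$-special closures are $C_1$ fields.
If $k$ satisfies $(W_p)$ for all $p$, then $k$ is $C_1^0$. If $k$ satisfies
$(W_2)$, then every quadratic form in more than $2^{m+1}$ variables over an
extension of $k$ of transcendence degree $m$ is isotropic.
\end{cor}

\begin{proof}
A hypersurface $Z$ of degree $d \le n$ is a member of a pencil whose
general member is rationally connected. Hogadi and Xu
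\cite[Theorem~1.2]{HX} prove that in characteristic $0$, such a
degeneration contains a geometrically integral subvariety, defined over the
ground field, whose smooth models are rationally connected. By
Theorem~\ref{main}, $Z$ has a point over a $p$-special closure. This gives
the first two assertions.

For the last, a compositum of the given field with a $2$-special closure of
$k$ is $C_{m+1}$, by the Lang-Nagata theorem. We may assume that the field
is finitely generated and replace $k$ by its algebraic closure in that
field. The compositum is then a union of extensions of odd degree, and
Springer's theorem applies.
\end{proof}

\subsection{How far are these fields from being PAC?} \label{pac subsection}

Call a finite chain $k = k_0 \subset k_1 \subset \dots \subset k_r$ a
\emph{genus $1$ tower} if each $k_{i+1}$ is the function field of
$R_{k_i'/k_i} D_i$, where $D_i$ is a genus $1$ curve over a finite
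extension $k'_i$ of $k_i$.

Starting from any field $k$, form the direct limit of the function fields
of all finite products of such Weil restrictions over $k$. Repeat this
construction countably many times, and call the union $\widetilde k$. It is
a filtered union of genus $1$ towers over $k$. A genus $1$ curve over a
finite extension of $\widetilde k$ descends to a finite extension of some
stage, and its Weil restriction acquires a point at the next stage. Hence
$\widetilde k$ satisfies $(W_p)$ for every $p$. Since Chow groups commute
with filtered unions of fields, Theorem~\ref{main} gives the following.

\begin{cor} \label{towers}
Let $X$ be a rationally connected variety over any field $k$ of
characteristic $0$, and let $z \in A_0(X)$. Then there is a genus $1$ tower
over whose top field $X$ has a zero-cycle of degree $1$ and $z$ vanishes.
\end{cor}

\begin{Prop} \label{not pac}
Let $A$ be a geometrically simple abelian variety of dimension at least $2$
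over $k$. Then the map $H^1(k, A) \to H^1(\widetilde k, A)$ is injective.
\end{Prop}

\begin{proof}
Let $P$ be a homogeneous space for $A$. The Weil restriction $W$ of a genus
$1$ curve is geometrically a product of elliptic curves. So every rational
map from $W$ to $P$ is constant. Thus $P(k_{i+1}) = P(k_i)$ at each step of
a genus $1$ tower, and $P(\widetilde k) = P(k)$.
\end{proof}

\begin{Ex}
Let $k = \bC(t)$ and let $A$ be a simple abelian surface over $\bC$. The
group $A(k) = A(\bC)$ is divisible, so $H^1(k, A[p]) \cong (k^*/k^{*p})^4$
injects into $H^1(k, A)$. By Proposition~\ref{not pac}, for every $p$ the
field $\widetilde k$ carries a homogeneous space of period $p$. So
$\widetilde k$ satisfies every $(W_p)$, but neither it nor any of its
$p$-special closures is PAC.
\end{Ex}

\begin{Ex}
Rational connectedness in Theorem~\ref{main} cannot be weakened to the
geometric vanishing of $A_0$. Let $k$ be a PAC field with
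$k^* \neq k^{*2}$, and let $X$ be an Enriques surface over $k$. Every
quadratic twist of its K3 double cover has a rational point. Hence
evaluating this cover gives a surjection $A_0(X) \to k^*/k^{*2}$.
\end{Ex}

\appendix

\section{Rational equivalence and symmetric powers}

Let $X$ be a rationally connected variety of positive dimension over a
large field $k$. Let $U_n \subset \Sym^n X$ be the open set of reduced
cycles, and choose a smooth projective compactification $Y_n$ of $U_n$. It
is dominated by $X^n$, so it is rationally connected. The closure of the
universal cycle gives a homomorphism $c : \CH_0(Y_n) \to \CH_0(X)$,
compatible with field extensions. It sends a rational point of $U_n$ to the
class of the corresponding cycle.

\begin{Lem} \label{symmetric}
Let $L/k$ be cyclic of degree $p$, with generator $\sigma$.
\begin{enumerate}
\item Suppose $z \in A_0(X)$ and $z_L = 0$. Then for some $n$ there are
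$a, b \in Y_n(k)$ which are $R$-equivalent over $L$ and satisfy
$z = c([b] - [a])$.
\item Suppose $x \in X(L)$ and $[x] = [\sigma x]$ in $\CH_0(X_L)$. Then for
some $n \equiv 1 \pmod p$ there is a point $y \in Y_n(L)$ which is
$R$-equivalent to $\sigma y$.
\end{enumerate}
\end{Lem}

\begin{proof}
Blowing up a smooth center induces a bijection on $R$-equivalence classes
\cite[Proposition~10]{CTS}. By resolution of indeterminacy, a rational map
of smooth projective varieties therefore induces a map on $R$-equivalence
classes. It agrees with the rational map wherever the latter is defined.
It is compatible with composition whenever the composite is generically
defined.

Let $F$ be $k$ or $L$. The addition maps
$Y_m \times Y_n \dashrightarrow Y_{m+n}$ make
\[\mc M(F) = \coprod_{n \ge 0} Y_n(F)/R\]
into a commutative monoid. By (F1), classes can be represented by reduced
cycles, and several classes by disjoint reduced cycles. So $c$ induces an
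additive map $\mc M(F) \to \CH_0(X_F)$. Moreover $\mc M(F)$ is generated by
the classes $\rho(P)$ of the closed points $P$ of $X_F$. Extend $\rho$
linearly to a map from the group of zero-cycles to the group completion of
$\mc M(F)$. We claim that $\rho$ vanishes on cycles which are rationally
equivalent to zero.

Let $\pi : \Gamma \to X_F$ be a nonconstant morphism from a smooth
connected projective curve. The rational maps
$\Sym^n \Gamma \dashrightarrow Y_n$ attach a class
$\rho_\Gamma(D) \in \mc M(F)$ to each effective divisor $D$ on $\Gamma$.
This class is additive in $D$. It is constant on linear systems, since they
are projective spaces. The claim therefore follows once we show that
$\rho_\Gamma(Q) = \rho(\pi_* Q)$ for each closed point $Q$ of $\Gamma$.

Put $F' = F(Q)$, $n = [F' : F]$, $P = \pi(Q)$ and $e = [F' : F(P)]$. The
two composites
\[R_{F'/F}\Gamma_{F'} \to \Sym^n \Gamma \dashrightarrow Y_n, \qquad
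R_{F'/F}\Gamma_{F'} \to R_{F'/F} X_{F'} \dashrightarrow Y_n\]
agree. So $\rho_\Gamma(Q)$ depends only on the induced $F'$-point of $X$.
Let $\Gamma'$ be the normalization of a curve in $X_F$ which is smooth at
$P$. Our $F'$-point factors through $\Gamma'$, and its image in
$\Sym^n \Gamma'$ is the divisor $eP$. Hence
\[\rho_\Gamma(Q) = \rho_{\Gamma'}(eP) = e\,\rho(P) = \rho(\pi_*Q),\]
which proves the claim.

It follows that if $y, y' \in \mc M(L)$ satisfy $c(y) = c(y')$, then
$y + w = y' + w$ for some $w \in \mc M(L)$. Every closed point of $X_L$
occurs in the base change of a closed point of $X$. After enlarging $w$, we
may therefore assume that it comes from $\mc M(k)$ and has degree divisible
by $p$.

For (1), write $z = c(b') - c(a')$ with $a', b' \in \mc M(k)$ of equal
degree. Apply the last paragraph to $a'_L$ and $b'_L$, and let $a, b$
represent $a' + w$ and $b' + w$. For (2), apply it to $x$ and $\sigma x$,
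and let $y$ represent $x + w$. Since $w$ comes from $k$, the point
$\sigma y$ represents $\sigma x + w = x + w$.
\end{proof}

\end{document}
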